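\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\bn}{\mathrm{bn}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Linear-Time Sparsification of Capacitated Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a graph with $n$ vertices, $m$ edges and arbitrary positive weights can be reduced to $O(n/\eps^2)$ edges in $O(m+n\log^{O(1)}n)$ time, with every cut preserved to within a factor of $1\pm\eps$. The Laplacian quadratic form is preserved as well. The number of edges is optimal, the running time does not depend on $\eps$, and it is linear once the average degree exceeds a fixed power of $\log n$. At every density, we find a cut sparsifier with $O(n\log n/\eps^2)$ edges in $O(m)$ time. We also prove the conjecture of Bencz\'ur and Karger that standard connectivity can replace strong connectivity in their Compression Theorem. This was previously known only with the loss of a logarithmic factor.
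\end{abstract}

\section{Introduction}

A \emph{cut sparsifier} of a graph is a reweighted subgraph in which every cut has nearly its original value. Bencz\'ur and Karger~\cite{BK} constructed one with $O(n\log n/\eps^2)$ edges, in $O(m\log^2n)$ time for unweighted graphs and $O(m\log^3n)$ time for weighted graphs. Later work has improved the time and the size separately.

For the same size, Fung, Hariharan, Harvey and Panigrahi~\cite{FHHP} achieved $O(m)$ time on unweighted graphs. With polynomially bounded weights their linear-time algorithm keeps $O(n\log^2n/\eps^2)$ edges. For arbitrary weights, the best time we know for $O(n\log n/\eps^2)$ edges is $O(m\min\{\alpha(n)\log(m/n),\log n\})$, due to Forster and de Vos~\cite{FdV}. Here $\alpha$ is the inverse Ackermann function.

Batson, Spielman and Srivastava~\cite{BSS} reduced the size to $O(n/\eps^2)$, even for the stronger \emph{spectral} sparsifiers. This is optimal already for cuts~\cite{CKST}. Lee and Sun~\cite{LS} reached this size in $m\cdot\mathrm{poly}(\log n,1/\eps)$ time, and Jambulapati, Reis and Tian~\cite{JRT} in $\tilde O(m/\eps^{3.5})$ time. The latest bound, due to Vaughn~\cite{Vaughn}, is $O(\eps^{-3}(m\log^2n+n\log^3n(\log\log n)^4))$. Running a cruder sparsifier first reduces $m$ to $\tilde O(n/\eps^2)$, but still leaves a term $\tilde O(n/\eps^5)$.

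\subsection{Results}

Our main result gives the optimal size with no logarithmic factor on $m$ and no dependence on $\eps$ in the time. All our algorithms succeed with high probability and accept arbitrary positive weights.

\begin{theorem}\label{thm:opt}
There is a constant $c_0$ such that an $\eps$-spectral sparsifier, and hence an $\eps$-cut sparsifier, with $O(n/\eps^2)$ edges can be constructed in $O(m+n\log^{c_0}n)$ time.
\end{theorem}

A graph with at most $n/\eps^2$ edges needs no work, so we obtain:

\begin{corollary}
If $m\ge n\log^{c_0}n$ or $\eps\le\log^{-c_0/2}n$, a sparsifier with $O(n/\eps^2)$ edges can be constructed in $O(m)$ time.
\end{corollary}

In the remaining range we do not get optimal size and optimal time together. We do get linear time for the size of~\cite{BK}, with no restriction on the input.

\begin{theorem}\label{thm:lin}
An $\eps$-cut sparsifier with $O(n\log n/\eps^2)$ edges can be constructed in $O(m)$ time. The only operations on weights are comparisons and additions.
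\end{theorem}

Our last result concerns the sampling rule. To \emph{compress} a graph with probabilities $p_e$ is to keep each edge independently with probability $p_e$, giving it weight $w_e/p_e$ if it is kept. The Compression Theorem of~\cite{BK} allows $p_e$ to be about $(w_e/k_e)\log n/\eps^2$, where $k_e$ is the strength of $e$. Bencz\'ur and Karger conjectured that $k_e$ could be replaced by the standard connectivity $\lambda_e\ge k_e$. Fung et al.~\cite{FHHP} proved this with $\log^2n$ in place of $\log n$. We remove the extra factor.

\begin{theorem}[Compression]\label{thm:comp}
There is a constant $C$ with the following property. Let $K\ge1$, $0<\eps<1$ and $\rho=CK(\ln n)/\eps^2$. If $p_e\ge\min\{1,\rho w_e/\lambda_e\}$ for every edge, then the compressed graph is an $\eps$-cut sparsifier with probability at least $1-n^{-K}$.
\end{theorem}

One factor of $\log n$ is necessary, since otherwise compressing a complete graph leaves isolated vertices.

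\subsection{Method}

The analysis in~\cite{FHHP} groups edges into logarithmically many connectivity scales. At each scale it counts the possible traces of a cut, using splitting-off, and pays a factor of $\log n$. We also use splitting-off, but we bound the \emph{entropy} of the trace given the traces at higher scales. We charge this entropy to what the trace reveals about individual edges. The same information cannot be revealed twice, so the charges telescope and $\log n$ is paid once. The passage from entropy to deviations is chaining in information-theoretic form, as in~\cite{AAV}.

Both algorithms repeatedly remove a constant fraction of the edges in linear time. With $d=m/n$, one round has error $O(\sqrt{(\log n)/d})$ for Theorem~\ref{thm:lin} and $O(1/\sqrt d)$ for Theorem~\ref{thm:opt}. The times and the errors then form geometric series.

For Theorem~\ref{thm:lin} we need a weighted analogue of the sparse certificate of Nagamochi and Ibaraki~\cite{NI}. Forster and de Vos use a packing of maximum spanning forests. We avoid computing such a packing by applying the sampling lemma of Karger, Klein and Tarjan~\cite{KKT} twice.

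For Theorem~\ref{thm:opt}, a round doubles or deletes edges according to random signs, as in~\cite{RR,JRT}. Independent signs lose a factor of $\sqrt{\log n}$. We show that, in a dense enough graph, the loss disappears if the signs are subgaussian and nearly preserve degrees within expanders. The analysis uses the inequality of Bandeira, Boedihardjo and van Handel~\cite{BBvH}. The idea of suppressing a few directions so that this inequality applies is due to Bansal, Jiang and Meka~\cite{BJM}. Degree constraints have been combined with matrix discrepancy for Eulerian graphs in~\cite{JSSTZ,PSZZ}. We produce the signs in one pass, using the self-balancing walk of Alweiss, Liu and Sawhney~\cite{ALS}. Every expensive computation is run on a uniform sample of the edges, in the spirit of~\cite{CLMMPS}.

\subsection{Definitions}

Throughout, $G=(V,E,w)$ is undirected with positive weights, and $0<\eps<1$. We assume that the input has no isolated vertices. Parallel edges are merged by a radix sort, so $m\le n^2$. We take $n$ larger than a suitable constant, since otherwise $G$ itself can be returned.

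The set of edges leaving $S\subseteq V$ is $\delta(S)$, and its total weight is the \emph{value} of the cut. The \emph{connectivity} $\lambda_e$ is the least value of a cut containing $e$. For $e=uv$ let $b_e=\chi_u-\chi_v$, where $\chi_u$ is a unit coordinate vector. The Laplacian is $L=\sum_ew_eb_eb_e^T$, and $L^+$ is its pseudoinverse. A reweighted subgraph is an \emph{$\eps$-cut sparsifier} if it preserves every cut value to within $1\pm\eps$. It is an \emph{$\eps$-spectral sparsifier} if it preserves $x^TLx$ to within $1\pm\eps$ for all $x$.

\emph{High probability} means $1-O(n^{-K})$ for any fixed $K$, on which hidden constants may depend. Arithmetic, comparisons, integer parts of logarithms, and draws of uniform or Gaussian variables take unit time. Entropy $\Ent$ and mutual information $\Inf$ use natural logarithms.

\subsection{Outline}

Section~\ref{sec:comp} proves the Compression Theorem. Section~\ref{sec:cert} constructs the weighted certificate and deduces Theorem~\ref{thm:lin}. Section~\ref{sec:opt}, which can be read independently, proves Theorem~\ref{thm:opt}.

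\section{Approximating Cuts via Standard Connectivity}\label{sec:comp}

We will study a random set $S\subseteq V$ with an arbitrary distribution. Let $x_u$ indicate $u\in S$, and let $X_e$ indicate $e\in\delta(S)$. The \emph{trace} of $S$ on a vertex set $U$ is the list of values $x_u+x_v\bmod2$ for $u,v\in U$. The trace on a partition is the list of traces on its parts.

\subsection{The Entropy of a Parity}

\begin{lemma}\label{lem:parity}
Let $X_1,\dots,X_r$ be $0/1$ random variables, possibly dependent or repeated, and let $B$ be their sum modulo $2$. Let $Y$ and $Z$ be finite random variables such that $B$ is a function of $Z$. Then
\[
\Ent(B\mid Y)\le\sum_j\bigl(\Inf(X_j;Z\mid Y)+2\E X_j\bigr).
\]
\end{lemma}
\begin{proof}
Both sides are averages over the value of $Y$, so we may take $Y$ constant. Let $p=\Pr[B=1]$, which we may assume is positive. Let $q_j=\E X_j$ and $a_j=\E[X_j\mid B=1]$. An odd sum is at least one, so $\sum a_j\ge1$ and $p\le\sum q_j$.

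For every $\theta$, the relative entropy of a Bernoulli($a$) variable with respect to a Bernoulli($q$) variable is at least $a\theta-\ln(1-q+qe^\theta)\ge a\theta-qe^\theta$. Now $\Inf(X_j;B)$ is at least $p$ times this relative entropy for $(a_j,q_j)$. Taking $\theta=\ln(1/p)$ gives
\[
\Inf(X_j;Z)\ge\Inf(X_j;B)\ge p\,a_j\ln(1/p)-q_j .
\]
Sum over $j$ and use $\Ent(B)\le p\ln(1/p)+p$.
\end{proof}

\subsection{One Connectivity Scale}

We use two classical theorems on multigraphs.
\begin{itemize}
\item Suppose all degrees are even. Then the edges at any vertex $s$ can be paired so that replacing each pair $as,sb$ by an edge $ab$ preserves the edge-connectivity between every two vertices other than $s$~\cite{Lovasz}. This is called \emph{splitting off} $s$.
\item A $2h$-edge-connected multigraph has $h$ edge-disjoint spanning trees~\cite{NW}. By doubling edges, it follows that a $\kappa$-edge-connected multigraph with nonnegative edge lengths has a spanning tree of length at most $2/\kappa$ times the total length.
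\end{itemize}

\begin{lemma}\label{lem:scale}
For each $k>0$ there is a partition $\mathcal P_k$ of $V$ such that
\begin{enumerate}
\item every edge with $\lambda_e\ge k$ lies inside a part, and
\item for every random set $S$ with trace $Z$ on $\mathcal P_k$, and every finite random variable $Y$,
\[
k\,\Ent(Z\mid Y)\le8\sum_ew_e\bigl(\Inf(X_e;Z\mid Y)+2\E X_e\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $M\ge1/\min_ew_e$ and put $\kappa=2Mk$. Replace each edge $e$ by $2\lceil Mw_e\rceil$ unit \emph{copies}, a number between $2Mw_e$ and $4Mw_e$. All degrees are now even. We will modify this multigraph, and each current edge $g$ will carry a set $P_g$ of copies. Initially $P_g=\{g\}$.

While vertices remain, let $U_j$ be an inclusion-minimal nonempty set of remaining vertices with fewer than $\kappa$ edges leaving it. One exists, because no edge leaves the set of all remaining vertices. Call the edges inside $U_j$ its \emph{inner} edges. Delete them, shrink $U_j$ to a vertex, and split that vertex off. A new edge carries the union of the sets of the two edges it replaces. Loops are discarded, and degrees stay even. The sets $U_1,U_2,\dots$ form $\mathcal P_k$. Note that the sets $P_g$ of all the inner edges are disjoint.

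A step does not decrease the connectivity between two vertices that remain. So no $U_j$ contains exactly one endpoint of an edge with $\lambda_e\ge k$. This proves the first claim.

Next, divide $U_j$ into two nonempty sets. By minimality, at least $\kappa$ edges leave each of them, while fewer than $\kappa$ leave their union. Hence more than $\kappa/2$ edges join them. Thus the inner edges make $U_j$ a $(\kappa/2)$-edge-connected graph.

Let $Z_j$ be the trace of $S$ on $U_j$, and let $B_g$ be the parity of the number of copies in $P_g$ that cross the cut. When $U_j$ is chosen, every current edge $g=ab$ satisfies
\begin{equation}\label{eq:inv}
x_a+x_b\equiv B_g+(\text{a function of }Z_1,\dots,Z_{j-1})\pmod2 .
\end{equation}
This is clear for $j=1$. It persists when $au$ and $u'b$, with $u,u'\in U_j$, are replaced by $ab$, because $Z_j$ determines $x_u+x_{u'}\bmod 2$.

Equation~\eqref{eq:inv} has two consequences. First, $B_g$ is a function of $Z$ for every inner edge $g$. Second, if $T_j$ is any spanning tree of the inner edges of $U_j$, then the bits $B_g$ for $g\in\bigcup_jT_j$ determine $Z_1,Z_2,\dots$ in turn.

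Give each copy of $e$ the length $\ell_e=\Inf(X_e;Z\mid Y)+2\E X_e$, and give $g$ the total length $\ell(g)$ of $P_g$. Take $T_j$ to be a shortest spanning tree. By Lemma~\ref{lem:parity},
\[
\Ent(Z\mid Y)\le\sum_j\sum_{g\in T_j}\Ent(B_g\mid Y)
\le\frac4\kappa\sum_{g\text{ inner}}\ell(g)
\le\frac4\kappa\cdot4M\sum_ew_e\ell_e=\frac8k\sum_ew_e\ell_e .\qedhere
\]
\end{proof}

\subsection{Combining the Scales}

Fix $c>0$. Let $J=\lceil3\log_2n\rceil$ and $k_i=c2^{-i}$ for $0\le i\le J$. From now on $Z_i$ denotes the trace of $S$ on $\mathcal P_{k_i}$. Put $Y_i=(Z_0,\dots,Z_i)$, with $Y_{-1}$ constant.

\begin{lemma}\label{lem:tele}
If the random cut $\delta(S)$ always has value at most $c$, then $\sum_{i=0}^Jk_i\Ent(Y_i)=O(c\log n)$.
\end{lemma}
\begin{proof}
Let $q_e=\E X_e$. Then $\sum w_eq_e\le c$, and $X_e$ is identically zero when $w_e>c$. The chain rule gives
\[
\sum_i\Inf(X_e;Z_i\mid Y_{i-1})\le\Ent(X_e)\le q_e\ln(1/q_e)+q_e\le q_e(1+\ln m)+1/m .
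\]
Apply Lemma~\ref{lem:scale} at each scale with $Y=Y_{i-1}$, and add:
\[
\sum_ik_i\Ent(Z_i\mid Y_{i-1})\le8\sum_{e:\,w_e\le c}w_e\bigl(q_e(1+\ln m)+1/m+2(J+1)q_e\bigr)=O(c\log n).
\]
Finally, $\Ent(Y_i)=\sum_{j\le i}\Ent(Z_j\mid Y_{j-1})$ and $\sum_{i\ge j}k_i\le2k_j$.
\end{proof}

\subsection{Proving the Compression Theorem}

Let $N_e$ be the compressed weight of $e$ minus $w_e$. These variables are independent with mean zero. If $p_e=1$ then $N_e=0$, and otherwise $w_e/p_e\le\lambda_e/\rho$. In both cases
\[
|N_e|\le\lambda_e/\rho,\qquad\E N_e^2\le w_e\lambda_e/\rho .
\]
Fix a power of two $c$ and a sign $\sigma$. Let $\mathcal B$ be the event that some cut with value in $(c/2,c]$ has $\sigma\sum_{e\in\delta(S)}N_e>\eps c/2$. The value of a nonempty cut is between $1$ and $m$ times the weight of its heaviest edge. So only $O(m\log n)$ choices of $c$ matter, and it suffices to show that $\pi=\Pr[\mathcal B]$ is at most $n^{-K-4}$. Assume $\pi>0$.

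Every edge in such a cut has $\lambda_e\le c$. The edges with $\lambda_e<k_J$ contribute at most $mc/(n^3\rho)\le\eps c/8$ to the error. The others lie in the classes $E_i=\{e:k_i\le\lambda_e<2k_i\}$, $0\le i\le J$.

Put $t=\eps/8$ and $\theta_i=t\rho/(2k_i)$. For $e\in E_i$ we have $|\theta_iN_e|\le1$, so
\[
\E\exp(\sigma\theta_iN_e)\le1+\theta_i^2\E N_e^2\le\exp(\theta_itw_e).
\]
Write $\Delta(F)=\sum_{e\in F}(\sigma N_e-tw_e)$. Then $\E\exp(\theta_i\Delta(F))\le1$ for each fixed $F\subseteq E_i$.

Now condition on $\mathcal B$, and let $S$ be the first witness to $\mathcal B$ in some fixed order. Let $\mu_i$ be the resulting distribution of $Y_i$. By the first claim of Lemma~\ref{lem:scale}, $\delta(S)\cap E_i$ is a function $F_i(Y_i)$ of $Y_i$. Therefore
\[
\E\bigl[\mu_i(Y_i)\,e^{\theta_i\Delta(F_i(Y_i))}\bigm|\mathcal B\bigr]
\le\frac1\pi\sum_y\mu_i(y)\,\E\,e^{\theta_i\Delta(F_i(y))}\le\frac1\pi ,
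\]
where the expectations in the sum are unconditional. Jensen's inequality turns this into
\[
\theta_i\,\E[\Delta(F_i(Y_i))\mid\mathcal B]\le\Ent(Y_i)+\ln(1/\pi),
\]
with the entropy taken under $\mu_i$. On $\mathcal B$ we have $\sum_i\Delta(F_i(Y_i))\ge\eps c/2-\eps c/8-tc=\eps c/4$. Lemma~\ref{lem:tele} now gives
\[
\frac{\eps c}4\le\frac2{t\rho}\sum_ik_i\bigl(\Ent(Y_i)+\ln(1/\pi)\bigr)
=O\Bigl(\frac c{\eps\rho}\Bigr)\bigl(\ln n+\ln(1/\pi)\bigr).
\]
Thus $\ln(1/\pi)\ge\Omega(\eps^2\rho)-\ln n$, which exceeds $(K+4)\ln n$ when $C$ is large. This proves Theorem~\ref{thm:comp}.\qed

\section{Finding Well-Connected Edges}\label{sec:cert}

\subsection{Bottlenecks}

Given edge weights and a set $R\subseteq E$, the \emph{bottleneck} $\bn_R(e)$ is the largest $W$ such that the endpoints of $e$ are joined by a path in $R$ whose edges all have weight at least $W$. It is $0$ if there is no path. The bottleneck is attained in a maximum spanning forest of $R$. Using the algorithm of~\cite{KKT} and offline path-minimum queries~\cite{DRT,King}, we can find the bottlenecks of $q$ given edges in $O(n+|R|+q)$ time with high probability. This needs only comparisons of weights.

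\begin{lemma}[\cite{KKT}]\label{lem:kkt}
Fix nonnegative weights, and let $R$ contain each edge independently with probability $1/k$, where $k$ is a positive integer. With probability at least $1-e^{-n/4}$, at most $2kn$ edges have weight greater than their bottleneck in $R$.
\end{lemma}
\begin{proof}
Scan the edges by decreasing weight. Call an edge a candidate if the earlier edges of $R$ do not connect its endpoints. Every edge heavier than its bottleneck is a candidate. Each candidate enters $R$ with probability $1/k$, and fewer than $n$ can do so. Apply the Chernoff bound to $2kn$ trials.
\end{proof}

\subsection{Weighted Certificates}

\begin{lemma}\label{lem:cert}
Given an integer $1\le k\le n$, with high probability we can find in $O(m+kn)$ time a set $F$ of at most $6kn$ edges such that $\lambda_e\ge kw_e/2$ for every $e\notin F$.
\end{lemma}
\begin{proof}
Assign each edge independently and uniformly to one of $k$ classes $R_1,\dots,R_k$. Let $\mu_e$ be the $\lceil k/2\rceil$-th largest of $\bn_{R_1}(e),\dots,\bn_{R_k}(e)$. The classes are disjoint, so $\lambda_e\ge k\mu_e/2$.

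If $w_e>\mu_e$, then $e$ is heavier than its bottleneck in at least $k/2$ classes. By Lemma~\ref{lem:kkt} and a union bound over the classes, this happens for at most $k\cdot2kn/(k/2)=4kn$ edges.

Computing every $\mu_e$ would take $km$ steps, so we compute only a few. Draw a fresh sample $R_0$ at rate $1/k$, and find $\mu_e$ for $e\in R_0$. Then, for every $e\in E$, find the bottleneck $\mu^*_e$ of $e$ in $R_0$ \emph{under the weights $\mu$}. Output $F=\{e:w_e>\mu_e^*\}$.

The weights $\mu$ are independent of $R_0$. So Lemma~\ref{lem:kkt} shows that at most $2kn$ edges have $\mu_e>\mu^*_e$, and hence $|F|\le6kn$. If $e\notin F$, its endpoints are joined by a path of edges $f$ with $\mu_f\ge w_e$. Any cut containing $e$ contains one of them, so its value is at least $\lambda_f\ge kw_e/2$.

With high probability $|R_0|=O(m/k+n)$. The bottleneck queries and linear-time selections for $R_0$ take $\sum_jO(n+|R_j|+|R_0|)=O(m+kn)$ time. The last set of queries takes $O(m+n)$ time.
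\end{proof}

\subsection{Repeated Compression}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
Let $m'$ be the current number of edges, and let $C'$ be a large constant. While $m'>C'n(\ln n)/\eps^2$, apply Lemma~\ref{lem:cert} with $k=\lfloor m'/(12n)\rfloor$. Keep $F$, and compress the other edges with probability $1/2$.

A round takes $O(m')$ time. As $|F|\le m'/2$, it leaves at most $0.8m'$ edges with high probability. Outside $F$ we have $w_e/\lambda_e\le2/k$, so Theorem~\ref{thm:comp} applies with $\rho=k/4$. The error of the round is therefore $O(\sqrt{n(\ln n)/m'})$.

The total time is within a constant factor of the first round's. The sum of the errors is within a constant factor of the bound for the last round, so it is $O(\eps/\sqrt{C'})$. For large $C'$ the compounded error is at most $\eps$.
\end{proof}

\section{Reaching the Optimal Size by Balancing}\label{sec:opt}

Until Section~\ref{sec:weights}, all weights lie in $[1,n^{O(1)}]$. We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Euclidean norm.

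\subsection{Tools}

We use five known results. The first two hold with high probability.

\begin{fact}[Expander decomposition~\cite{SW}, with Cheeger's inequality]\label{f:exp}
In $O(\log^7m')$ time per edge, the vertices of an unweighted $m'$-edge graph can be partitioned so that at most $m'/100$ edges join different parts, and each part $U$ satisfies
\[
\sum_{uv\in E(U)}(x_u-x_v)^2\ge\Omega(\log^{-6}m')\sum_{u\in U}\deg_U(u)(x_u-\bar x_U)^2\quad\text{for all }x.
\]
Here $\deg_U$ is the degree inside $U$, and $\bar x_U$ is the $\deg_U$-weighted mean of $x$.
\end{fact}

\begin{fact}[\cite{SS}]\label{f:er}
In $\log^{O(1)}n$ time per edge and vertex, one can compute vectors $\zeta_u$ of dimension $O(\log n)$ such that $|\zeta_u-\zeta_v|^2$ is within a factor of $2$ of $(\chi_u-\chi_v)^TL^+(\chi_u-\chi_v)$ whenever $u$ and $v$ are connected.
\end{fact}

\begin{fact}[Matrix Bernstein~\cite{Tropp}]\label{f:bern}
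Let $M_j$ be independent positive semidefinite $n\times n$ matrices with $\|M_j\|\le h$ and $\|\sum\E M_j\|\le\mu$. Then $\|\sum(M_j-\E M_j)\|\le\mu/2$ with probability at least $1-2ne^{-\mu/(10h)}$.
\end{fact}

\begin{fact}[{\cite[Theorem 1.2]{BBvH}}]\label{f:free}
Let $X$ be a symmetric $n\times n$ matrix with centered, jointly Gaussian entries. Put $\sigma^2=\|\E X^2\|$ and $v^2=\sup_{\|Y\|_F\le1}\E\ip XY^2$. Then
\[
\E\|X\|=O\bigl(\sigma+\sqrt{\sigma v}\log^{3/4}n\bigr)=O\bigl(\sigma+v\log^{3/2}n\bigr).
\]
\end{fact}

\begin{fact}[{Talagrand's comparison theorem, see~\cite[Sections 8.5--8.6]{Ver}}]\label{f:tal}
Let $s$ be a random vector with $\E e^{\ip gs}\le e^{g^T\Sigma g}$ for all $g$. Let $\gamma\sim N(0,\Sigma)$, and let $T=-T$ be a bounded set. With probability at least $1-2e^{-u^2}$,
\[
\sup_{g\in T}\ip gs=O\Bigl(\E\sup_{g\in T}\ip g\gamma+u\sup_{g\in T}\sqrt{g^T\Sigma g}\Bigr).
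\]
\end{fact}

Let $\Lambda=\lceil\ln n\rceil^a$, where the constant $a\ge7$ is large enough that Facts~\ref{f:exp} and~\ref{f:er} cost $O(\Lambda)$ per edge and vertex. The constant in the inequality of Fact~\ref{f:exp} is then at least $1/\Lambda$. The next four subsections prove the following lemma.

\begin{lemma}\label{lem:round}
Let $d=m/n\ge\Lambda^{10}$. With high probability, in $O(m)$ time we can delete at least $m/6$ edges and double the weights of some others so that the result is an $O(1/\sqrt d)$-spectral sparsifier.
\end{lemma}

Put $p=1/\Lambda$ and $D=d/\Lambda^4$. Define
\[
A_e=w_eL^{+/2}b_eb_e^TL^{+/2},\qquad\tau_e=\|A_e\|=w_eb_e^TL^+b_e .
\]
Then $\sum A_e\preceq I$ and $A_e^2=\tau_eA_e$. Multiplying each $w_e$ by $1+s_e$ causes relative spectral error $\|\sum s_eA_e\|$.

\subsection{Expanders from a Sample}

The \emph{class} of an edge is the integer $i$ with $2^i\le w_e<2^{i+1}$. There are at most $\Lambda$ classes. A \emph{slot} is a pair $(i,u)$ of a class and a vertex. We view an edge $uv$ of class $i$ as joining the slots $(i,u)$ and $(i,v)$.

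Sample each edge with probability $p$ to get a set $R$. With high probability $|R|=\Theta(pm)$ and $|R|\le2pm$. Apply Fact~\ref{f:exp} to the unweighted graph that $R$ forms on the slots. We may assume that each part lies in one class. A slot is a \emph{port} if its degree inside its part is at least $d/(100\Lambda^2)$. An edge of $G$ is \emph{eligible} if it joins two ports of the same part. All this takes $O(m)$ time. Let $L_R\preceq L$ be the Laplacian of $R$ with the original weights.

\begin{lemma}\label{lem:ports}
With high probability at least $3m/4$ edges are eligible. Moreover, there are vectors $f_\alpha\in\mathbb R^V$, one for each port, such that
\begin{equation}\label{eq:ports}
\sum_\alpha f_\alpha f_\alpha^T\preceq L_R/D,
\qquad
w_eb_eb_e^T=\theta_e(f_\alpha-f_\beta)(f_\alpha-f_\beta)^T
\end{equation}
for every eligible edge $e$. Here $\alpha,\beta$ are the ports of $e$, and $\theta_e=w_e/2^{i+1}\le1$ for $e$ in class $i$.
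\end{lemma}
\begin{proof}
The number of ineligible edges in $R$ is at most $|R|/100+n\Lambda\cdot d/(100\Lambda^2)\le3pm/100$. Make each slot that is not a port into a singleton part. The ineligible edges are then exactly those crossing a partition of the slots, and there are at most $(n\Lambda)^{n\Lambda}$ partitions. If more than $m/4$ edges cross a fixed partition, the probability that at most $pm/8$ of them are sampled is at most $e^{-pm/32}$. Since $pm\ge n\Lambda^9$, a union bound proves the first claim.

For a port $\alpha=(i,u)$ in the original part $U$, define $f_\alpha$ by $\ip{f_\alpha}x=2^{(i+1)/2}(x_u-\bar x_U)$. The means cancel in $f_\alpha-f_\beta$, which gives the identity. Edges of class $i$ have weight at least $2^i$, so Fact~\ref{f:exp} gives
\[
x^TL_Rx\ge\frac1\Lambda\cdot\frac d{100\Lambda^2}\cdot\frac12\sum_\alpha\ip{f_\alpha}x^2\ge D\sum_\alpha\ip{f_\alpha}x^2 .\qedhere
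\]
\end{proof}

In particular, every eligible edge satisfies
\begin{equation}\label{eq:crude}
w_eb_eb_e^T\preceq2L_R/D,\qquad\tau_e\le2/D .
\end{equation}

\subsection{Controlling the Variance}

The bound~\eqref{eq:crude} is weaker than $O(1/d)$ by a polylogarithmic factor. We recover this factor with a test that takes constant time per edge.

\begin{lemma}\label{lem:active}
With high probability, in $O(m)$ time we can find a set of at least $m/3$ eligible edges, called \emph{active}, such that $\|\sum_{e\text{ active}}A_e^2\|\le300/d$.
\end{lemma}
\begin{proof}
Let $F$ be the set of eligible edges and put $L'=L_R+L_F\preceq2L$. Form a graph $G'$ by adding to $R$ a fresh compression of $F$ with probability $p$. After normalizing by $L'$, each random term has norm at most $2/(pD)\le2\Lambda^{-5}$, by~\eqref{eq:crude}. Fact~\ref{f:bern} with $\mu=1$ gives
\[
\tfrac12L'\preceq L_{G'}\preceq\tfrac32L'\preceq3L .
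\]
The graph $G'$ has $O(pm)$ edges, so we can apply Fact~\ref{f:er} to it in $O(m)$ time. The endpoints of an eligible edge $e=uv$ are connected in $R$. Put $t_e=w_e|\zeta_u-\zeta_v|^2$. Then
\[
\tau_e\le6t_e,\qquad\sum_{e\in F}t_e\le4\,\mathrm{tr}(L'^+L_F)\le4n .
\]
So at least $m/2$ eligible edges have $t_e\le16/d$.

Evaluating $t_e$ would take $\log n$ steps, so we estimate it instead. Draw $r=\Lambda^9$ independent matrices $\Gamma_j$, each with two rows of independent standard Gaussians. Store all the vectors $\Gamma_j\zeta_u$, in time $O(nr\log n)=O(m)$. Each eligible edge picks an independent uniform index $j$ and becomes active if
\[
w_e|\Gamma_j\zeta_u-\Gamma_j\zeta_v|^2\le64/d .
\]
For fixed $e$ and $j$, the left side is exponentially distributed with mean $2t_e$. The test therefore passes with probability $\pi_e=1-e^{-32/(dt_e)}$. This is at most $192/(d\tau_e)$, and it exceeds $0.86$ when $t_e\le16/d$.

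Let $\hat\pi_e$ be the fraction of the $r$ matrices for which $e$ passes. By Hoeffding's inequality, with high probability $|\hat\pi_e-\pi_e|\le\Lambda^{-4}$ for all $e$. Fix matrices for which this holds. The edges now become active independently, with probabilities $\hat\pi_e$. At least $0.4m$ are active in expectation, and so at least $m/3$ with high probability.

Finally, $\hat\pi_e\tau_e\le192/d+2\Lambda^{-4}/D=194/d$. Hence the expectation of $\sum_{e\text{ active}}\tau_eA_e$ has norm at most $\mu=194/d$. Each term has norm at most $h=4/D^2$, and $\mu/h\ge\Lambda^2$. Fact~\ref{f:bern} completes the proof.
\end{proof}

\subsection{Choosing the Signs}

Number the active edges $1,\dots,q$. Let $B$ be the matrix with one row per port, whose column $B_e$ has entry $\theta_e$ at the two ports of $e$ and zero elsewhere. Thus $|B_e|^2\le2$, and $Bs$ records the scaled change of degree at each port.

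We run the walk of~\cite{ALS}. We need a joint bound on $s$ and $Bs$, of the kind used in experimental design~\cite{HSSZ,ADMR}, and we include a proof.

\begin{lemma}\label{lem:walk}
In $O(m)$ time we can draw $s\in\mathbb R^q$ such that $s\in\{\pm1\}^q$ with high probability, and for all vectors $x,z$,
\begin{equation}\label{eq:mgf}
\E\exp\bigl(\ip xs+\ip z{Bs}\bigr)\le\exp\bigl(|x|^2+\Lambda|z|^2\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Start with $y_0=0$. At step $t$, compute $a_t=\ip{y_{t-1}}{B_t}/\Lambda$. If $|a_t|\le1$, draw $s_t\in\{\pm1\}$ with mean $-a_t$. Otherwise set $s_t=-a_t$. Then put $y_t=y_{t-1}+s_tB_t$. Each step takes constant time.

Let $\eta_t=s_t+a_t$. Given the past, $\eta_t$ has mean zero and lies in an interval of length $2$. Hoeffding's lemma gives $\E e^{\ip g\eta}\le e^{|g|^2/2}$ for every fixed $g$.

The recurrences $s_t=\eta_t-\ip{y_{t-1}}{B_t}/\Lambda$ and $y_t=y_{t-1}+s_tB_t$ express $s$ and each $y_t$ as fixed linear functions of $\eta$. For every real vector $\eta$, since $\Lambda\ge4$,
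\[
\frac{|y_t|^2-|y_{t-1}|^2}\Lambda
=2s_t(\eta_t-s_t)+\frac{s_t^2|B_t|^2}\Lambda
\le2s_t\eta_t-\tfrac32s_t^2\le2\eta_t^2-s_t^2 .
\]
Summing shows that the linear map $\eta\mapsto(s_1,\dots,s_t,y_t/\sqrt\Lambda)$ has norm at most $\sqrt2$. Its adjoint has the same norm. This proves~\eqref{eq:mgf}, both for the whole walk and for every prefix.

Apply the bound for the first $t-1$ steps with $x=0$ and $z=\pm B_t/4$. It gives $\E e^{\pm\Lambda a_t/4}\le e^{\Lambda/8}$, so $\Pr[|a_t|>1]\le2e^{-\Lambda/8}$. A union bound over $t$ finishes the proof.
\end{proof}

\subsection{Proving the Round Is Accurate}

All sums over $e$ now run over the active edges. Optimizing~\eqref{eq:mgf} over the decompositions $g=x+B^Tz$ shows that $\E e^{\ip gs}\le e^{g^T\Sigma g}$, where
\begin{equation}\label{eq:sigma}
g^T\Sigma g=\min_{g=x+B^Tz}\bigl(|x|^2+\Lambda|z|^2\bigr),
\qquad\Sigma=(I+B^TB/\Lambda)^{-1}\preceq I .
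\end{equation}
Let $\gamma\sim N(0,\Sigma)$ and $X=\sum\gamma_eA_e$. We bound the two parameters in Fact~\ref{f:free}.

Since $\Sigma\preceq I$, every vector $y$ satisfies $\E|Xy|^2\le\sum|A_ey|^2$. Lemma~\ref{lem:active} therefore gives $\sigma^2\le300/d$.

To bound $v$, it is enough to consider a symmetric $Y$ with $\|Y\|_F\le1$. Let $\Phi$ be the matrix with columns $L^{+/2}f_\alpha$, and put $W=\Phi^TY\Phi$. By~\eqref{eq:ports}, $\|\Phi\|^2\le1/D$, and so $\|W\|_F\le1/D$. Also by~\eqref{eq:ports}, an edge with ports $\alpha,\beta$ has
\[
g_e:=\ip{A_e}Y=-2\theta_eW_{\alpha\beta}+\theta_e(W_{\alpha\alpha}+W_{\beta\beta}).
\]
This is a decomposition $g=x+B^Tz$ with $x_e=-2\theta_eW_{\alpha\beta}$ and $z_\alpha=W_{\alpha\alpha}$. There are no parallel edges, so distinct edges have distinct pairs of ports. By~\eqref{eq:sigma},
\[
\E\ip XY^2=g^T\Sigma g\le4\sum_{\alpha\ne\beta}W_{\alpha\beta}^2+\Lambda\sum_\alpha W_{\alpha\alpha}^2\le\Lambda/D^2 .
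\]
Thus $v\le\Lambda^{9/2}/d$, and $v\ln^{3/2}n\le\Lambda^5/d\le1/\sqrt d$. Fact~\ref{f:free} gives $\E\|X\|=O(1/\sqrt d)$.

Now apply Fact~\ref{f:tal} with $T=\{\pm(y^TA_ey)_e:|y|\le1\}$ and $u=O(\sqrt{\log n})$. Taking $Y=yy^T$ shows that $g^T\Sigma g\le v^2$ on $T$. So with high probability
\[
\Bigl\|\sum s_eA_e\Bigr\|=O\bigl(\E\|X\|+v\sqrt{\log n}\bigr)=O(1/\sqrt d).
\]
The same bound holds for $-s$. Use whichever of $s$ and $-s$ has more entries equal to $-1$, and multiply the weight of each active edge by $1+s_e$. At least half of the active edges disappear. This proves Lemma~\ref{lem:round}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:opt} for polynomially bounded weights]
Apply Lemma~\ref{lem:round} as long as the graph has more than $n\max\{\Lambda^{10},\eps^{-2}\}$ edges. There are $O(\log n)$ rounds, so the weights stay polynomially bounded. The times sum to $O(m)$ and the errors sum to $O(\eps)$.

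If at most $n/\eps^2$ edges remain, we are done. Otherwise $1/\eps<\Lambda^5$ and at most $n\Lambda^{10}$ edges remain. We then run the algorithm of~\cite{LS} or~\cite{JRT}, which finds an $\eps$-spectral sparsifier with $O(n/\eps^2)$ edges in $\mathrm{poly}(\log n,1/\eps)$ time per edge. This takes $n\log^{O(1)}n$ time. Starting with a small constant multiple of $\eps$ makes the total error at most $\eps$.
\end{proof}

\subsection{Arbitrary Weights}\label{sec:weights}

We finish by adapting the windowing method of~\cite{BK}. We may assume $\eps\ge n^{-1/2}$, since otherwise $m\le n/\eps^2$.

Let $N=n^{10}$. Compute a maximum spanning forest $T$. For each edge $e$, find the lightest edge on its path in $T$, whose weight is $\bn_T(e)\ge w_e$. Discard $e$ if $w_e<\bn_T(e)/N$. Otherwise put $e$ in the graph $G_j$, where $j=\lfloor\log_N\bn_T(e)\rfloor$. The weights in $G_j$ lie in $[N^{j-1},N^{j+1})$.

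Obtain $\hat G_j$ from $G_j$ by contracting the edges of $T$ of weight at least $N^{j+2}$. Drop isolated vertices and merge parallel edges, remembering one original edge for each merged edge. The $T$-path of an edge of $G_j$ has all its weights at least $N^j$, and one of them is below $N^{j+1}$. So no loops arise, and each vertex of $\hat G_j$ meets an edge of $T$ with weight in $[N^j,N^{j+2})$. An edge of $T$ lies in this range for two values of $j$. Hence the graphs $\hat G_j$ have at most $4n$ vertices in all.

These graphs can be built in $O(m+n\log n)$ time. Sort $T$, and group the edges of $G$ by their lightest path edges. Process the nonempty levels in decreasing order, relabeling the smaller side at each contraction. One radix sort then merges all parallel edges.

Scale each $\hat G_j$ by $N^{1-j}$ and take the disjoint union, padded to $4n$ vertices. Its weights lie in $[1,n^{22}]$, so we can sparsify it with error $\eps/2$. This sparsifies each $\hat G_j$. Undo the scaling and place each new weight on the remembered original edge, obtaining a reweighted subgraph $G'_j$ of $G_j$. We output $\sum_jG'_j$.

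To check accuracy, fix $x$ and let $\mathcal E=x^TLx$. If $u$ and $v$ are joined by a path with all weights at least $W$, then Cauchy--Schwarz gives $(x_u-x_v)^2\le n\mathcal E/W$. So the discarded edges contribute at most $n^3\mathcal E/N$ to $\mathcal E$.

Define $x^j$ by giving all vertices of a set contracted at level $j$ the $x$-value of one of its members. Then $(x_u-x^j_u)^2\le n\mathcal E/N^{j+2}$. At $x^j$, the quadratic forms of $G_j$ and $G'_j$ agree to within $1\pm\eps/2$. Weighted degrees in $\hat G_j$ are also preserved to this accuracy, so $G_j$ and $G'_j$ each have total weight at most $2|E(G_j)|N^{j+1}$. For either family of graphs, with Laplacians $L_j$, the triangle inequality gives
\[
\Bigl|\Bigl(\sum_jx^TL_jx\Bigr)^{1/2}-\Bigl(\sum_j(x^j)^TL_jx^j\Bigr)^{1/2}\Bigr|
\le\Bigl(\sum_j2|E(G_j)|N^{j+1}\cdot\frac{4n\mathcal E}{N^{j+2}}\Bigr)^{1/2}
\le\Bigl(\frac{8n^3\mathcal E}N\Bigr)^{1/2}.
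\]
The total relative error is thus $\eps/2+O(n^{-3})\le\eps$. This completes the proof of Theorem~\ref{thm:opt}.\qed

\section{Conclusion}

The strongest statement one could hope for is that $O(n/\eps^2)$ edges can be reached in $O(m)$ time for every graph and every $\eps$. We have proved it except when both $m<n\log^{c_0}n$ and $\eps>\log^{-c_0/2}n$. In that range we can have either the optimal size, in $n\log^{O(1)}n$ time, or linear time, with an extra factor of $\log n$ in the size. Our exponent $c_0$ is large, and we have not tried to reduce it.

Tuning the parameters is unlikely to close the range. When the average degree is well below $\log n$, random signs can be expected to fail on some small dense subgraph. We do not know how to find and repair all such failures in linear time.

\end{document}
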